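\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{note}{Note}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\img}{\sqrt{-1}}
\newcommand{\Ahat}{\hat{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ch}{ch}

\title{Highly connected manifolds and vanishing theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A closed connected spin manifold with a non-trivial circle action has
vanishing $\Ahat$-genus, by Atiyah and Hirzebruch \cite{AH}. If the
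equivariant first Pontrjagin class comes from $BS^1$, for instance if the
manifold is $4$-connected, then the whole Witten genus vanishes \cite{L}.
On the complex side, a divisibility condition on the first Chern class leads to
rigidity and vanishing theorems for elliptic genera of level $N$
\cite{W,T,BT,Hi}, which Hattori \cite{Ha2} carried over to stably almost
complex orbifolds. These theorems use a single characteristic class, $p_1$ or
$c_1$. They apply to special series of twisted Dirac operators, whose indices
make up modular forms. What does one gain if the higher characteristic classes
vanish as well? The closest earlier answer is due to Dessai
\cite[Theorem 1.3]{D}, who built on \cite{HS}. For a $4b$-connected spin
manifold with a non-trivial circle action, the first $b+1$ coefficients of the
elliptic genus in the $\Ahat$-cusp are zero. This again concerns one special
series.

We show that on a highly connected manifold \emph{all} twisted Dirac operators
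of small degree have vanishing index. By Theorem \ref{thm:vanishing}, if a
$16b$-connected manifold admits a non-trivial circle action, then the Dirac
operator twisted by any bundle of tensors of degree at most $b$ has
equivariant index zero. There is a parallel statement for stably almost
complex manifolds. For the particular operators considered by Dessai, his
constant is better than ours.

The new obstructions are numerous enough to determine the rational bordism
class in a wide range of dimensions (Theorem \ref{thm:gap}). In particular,
for every $\varepsilon>0$ and all large $m$, an $\varepsilon m$-connected
$m$-manifold with a non-trivial circle action has vanishing signature, and all
its Pontrjagin numbers are zero. The Witten genus and the elliptic genus cannot
account for this. They impose $O(m)$ linear conditions, while already for
$\varepsilon=1/5$ the number of independent Pontrjagin numbers grows like
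$m^3$.

The range is close to the best possible. Let $m(d)$ be the least dimension of
a closed $d$-connected manifold with a non-trivial circle action and a non-zero
Pontrjagin number. Theorem \ref{thm:threshold} states that
\[
 \Bigl(\frac12-o(1)\Bigr)\frac{d\log d}{\log\log d}\ \le\ m(d)\ \le\ C\,d\log d ,
\]
and that $d\log d$ is the exact order for semi-free actions. For general
actions we have not been able to remove the factor $\log\log d$.

As in \cite{L} and \cite{Ha2}, we start from the cancellation of poles in the
fixed point formula. For a general twisting bundle there is no modular
transformation law. We return instead to the estimate at $0$ and $\infty$ used
in \cite{AH} and \cite{Ha1}. It applies when the sum of the weights is large
compared with the largest weight, which fails for general actions. The main
point of the paper, Proposition \ref{prop:weights}, is that the vanishing of
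low characteristic classes forces such an inequality on every part of the fixed
point set that contributes to the formula.

Section 2 contains the definitions and the statements of the main theorems. In
Section 3 we write down the fixed point formula and sort its terms by type. The
inequality for the weights is proved in Section 4, and the vanishing theorems
are deduced from it in Section 5. Section 6 treats semi-free actions and
constructs the examples.

\section{Twisted Dirac operators}

Throughout, $M$ is a closed connected manifold of dimension $m=2n>0$ with a
non-trivial smooth action of $S^1$. We treat two cases together.

\begin{itemize}
\item[(R)] $M$ is spin. We put $V=TM\otimes\C$ and $\kappa=2$, and $D$ is the
Dirac operator. It is equivariant for the double covering of $S^1$.
\item[(C)] $M$ has an invariant stably almost complex structure, that is, an
invariant complex structure on $TM\oplus\R^l$, with the trivial action on
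$\R^l$. We denote this complex bundle by $V$ and put $\kappa=1$, and $D$ is
the spin-c Dirac operator.
\end{itemize}
By characteristic numbers we mean Pontrjagin numbers in case (R) and Chern
numbers in case (C).

A \emph{tensor bundle of degree at most $b$} is an integral linear combination
of tensor products of bundles $\Lambda^aV$ and $\Lambda^aV^*$, where in each
product the exponents $a$ add up to at most $b$. Every Schur functor of degree
at most $b$, applied to $V$, gives an example. So do the Adams operations
$\psi^kV$ for $|k|\le b$. Here $\psi^{-k}V=\psi^kV^*$ and $\psi^0V=\rank V$.

Let $u$ be the generator of $H^2(BS^1)$, and put
\[
 P_r=r!\,\ch^{S^1}_r(V)\in H^{2r}_{S^1}(M;\Q).
\]
For an integer $h\ge1$ we consider the condition
\[
 (A_h)\qquad P_r\ \text{is a rational multiple of $u^r$ for } 1\le r\le h.
\]
In case (R) we have $P_r=0$ for odd $r$. So $(A_1)$ always holds, $(A_{2i})$
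implies $(A_{2i+1})$, and $(A_3)$ is the condition on the equivariant first
Pontrjagin class mentioned in Section 1.

We call $M$ \emph{rationally $d$-connected} if $H^i(M;\Q)=0$ for $0<i\le d$.
Then the Serre spectral sequence of the Borel construction shows that
$H^{2r}_{S^1}(M;\Q)$ is spanned by $u^r$ for $2r\le d$. Hence $(A_h)$ holds
with $h=\lfloor d/2\rfloor$.

\begin{thm}\label{thm:vanishing}
Assume $(A_h)$, and let $b<h/(4\kappa)$. Then the equivariant index of
$D\otimes E$ is zero for every tensor bundle $E$ of degree at most $b$.

In particular this holds if $M$ is rationally $16b$-connected in case
\textup{(R)}, or rationally $(8b+2)$-connected in case \textup{(C)}.
\end{thm}

\begin{note}
For $b=0$ in case (R) this is the theorem of \cite{AH}. For large $h$ the bound
$h/(4\kappa)$ can be almost doubled; see Remark \ref{rem:constant}.
\end{note}

\begin{thm}\label{thm:gap}
Let $d$ be a positive multiple of $16$, and let $M$ be rationally
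$d$-connected. If
\[
 \Bigl(\frac{4m}{d}\Bigr)^{2m/d}\le m ,
\]
then all characteristic numbers of $M$ vanish.
\end{thm}

Taking $d=16\lfloor\varepsilon m/16\rfloor$, we obtain the following.

\begin{coro}
For every $\varepsilon>0$ there is an $m_0$ with the following property. If
$m\ge m_0$, then every closed $\varepsilon m$-connected $m$-manifold with a
non-trivial circle action has zero signature and zero Pontrjagin numbers. If the
action preserves a stably almost complex structure, then the manifold bounds as
a stably almost complex manifold.
\end{coro}

Thus such a manifold with a non-zero Pontrjagin number has finite isometry group
for every Riemannian metric.

Let $m(d)$ be as in Section 1. Define $m_{sf}(d)$ in the same way, allowing only
semi-free actions. Clearly $m(d)\le m_{sf}(d)$.

\begin{thm}\label{thm:threshold}
There is a constant $C$ such that, as $d\to\infty$,
\begin{gather*}
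 m(d)\ge\Bigl(\frac12-o(1)\Bigr)\frac{d\log d}{\log\log d},\\
 (1-o(1))\,d\log_3d\le m_{sf}(d)\le C\,d\log d .
\end{gather*}
\end{thm}

\section{The fixed point formula}

From now on we assume $(A_h)$ for some $h\ge1$. Let $F$ be a component of the
fixed point set. We decompose
\[
 V|F=\bigoplus_{w\in\Z}V_w ,
\]
where $t\in S^1$ acts on $V_w$ by $t^w$. The normal bundle of $F$ is a sum
$\bigoplus_{w>0}N_w$ of complex bundles with positive weights. In case (R) we
have $V_w=N_w$ and $V_{-w}=\overline{N}_w$ for $w>0$, and $V_0=TF\otimes\C$. In
case (C) we have $N_w=V_w\oplus\overline{V}_{-w}$, and $V_0$ is the stable
tangent bundle of $F$. The orientation of $M$ and the complex structures of the
$N_w$ orient $F$. A sum or product over $y\in N_w$ is taken over the Chern roots
of $N_w$, and similarly for $V_w$.

For an equivariant virtual bundle $E$ with $E|F=\bigoplus E_w$, put
$\ch_z(E)=\sum_w e^{wz}\ch(E_w)$ and
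\begin{equation}\label{eq:fix}
 I_E(z)=\sum_F\int_F\Ahat(F)\ch_z(E)\prod_{w>0}\ \prod_{y\in N_w}
 \frac{1}{2\sinh((wz+y)/2)} .
\end{equation}
We use the fixed point theorem of \cite{AS}, see also \cite{AH,Ha1}. In case (R)
it says that $I_E(z)$ is the equivariant index of $D\otimes E$ at $t=e^z$. In
case (C) the integrand for the index has the further factor
$\exp(c_1^{S^1}(V)/2)$. By $(A_1)$ this factor is $e^{cz/2}$, with the same
integer $c$ for all $F$. In both cases, therefore, \emph{$I_E$ is a Laurent
polynomial in $e^{z/2}$}, it vanishes if and only if the equivariant index does,
and
\[
 I_E(0)=\Ahat(M,E):=\int_M\Ahat(M)\ch(E).
\]

The \emph{type} of $F$ is the sequence $\tau=(n_w)_{w\in\Z}$, where
$n_w=\rank V_w$. Let $F_\tau$ be the union of the components of type $\tau$.
They all have the same dimension $2f_\tau$. We put
\[
 \pi_j(w)=\sum_{y\in V_w}y^j\in H^{2j}(F_\tau;\Q)\qquad(j\ge1).
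\]
We call $\tau$ \emph{essential} if some monomial in the classes $\pi_j(w)$ has
non-zero integral over $F_\tau$. The monomial $1$ is allowed.

Suppose that $E$ is a linear combination of tensor bundles with coefficients in
the representation ring of $S^1$. Only such $E$ will occur. On $F_\tau$ the
integrand of \eqref{eq:fix} is then a polynomial in the $\pi_j(w)$, with
coefficients depending only on $\tau$ and $z$. Hence \emph{only essential types
contribute to $I_E$}. If there are none, then $I_E=0$. Otherwise we put
\[
 W=\max\{|w| : n_w>0\text{ for some essential type}\}.
\]
Since $M$ is connected and the action is non-trivial, every fixed component has
positive codimension. So $W\ge1$, and
\begin{equation}\label{eq:s}
 s_\tau=\sum_{w>0}w\rank N_w=\frac1\kappa\sum_w|w|\,n_w
\end{equation}
is positive for every type.

The restriction of $P_r$ to $F_\tau$ is $\sum_w\sum_{y\in V_w}(wu+y)^r$.
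Comparing the coefficients of the powers of $u$, we get from $(A_h)$
\begin{align}
 &\sum_w n_ww^r\ \text{ is independent of $\tau$}\qquad(0\le r\le h),
 \label{eq:mom0}\\
 &\sum_w\pi_j(w)\,w^r=0\qquad(j\ge1,\ r\ge0,\ r+j\le h).\label{eq:momj}
\end{align}

\section{Proof of main theorems; I the weights}

In this section we assume that there is an essential type.

\begin{prop}\label{prop:weights}
Let $\Pi$ be an even real polynomial of degree at most $h$, with $\Pi(0)=0$ and
$\Pi\ge0$ on $[-1,1]$. Put
\[
 \mu=\min_{0\le x\le1}\bigl(\Pi(x)+\Pi(1-x)\bigr).
\]
Then every essential type satisfies
\[
 \sum_w n_w\,\Pi(w/W)\ge h\mu .
\]
\end{prop}

By \eqref{eq:mom0} the left hand side does not depend on the type. We denote it
by $S$. For an essential type all its terms are non-negative. We shall assume
\begin{equation}\label{eq:small}
 S<h\mu
\end{equation}
and show that some $I_E$ has a pole at $z=2\pi\img/W$.

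The expansion of \eqref{eq:fix} at this point only sees the weights modulo $W$.
The next three lemmas show that, under \eqref{eq:small}, no information is lost
by this reduction.

\begin{lemm}\label{lemm:difference}
Let $\alpha_w$, $|w|\le W$, be elements of a $\Q$-vector space such that
\begin{equation}\label{eq:residue}
 \sum_{w\equiv x \bmod W}\alpha_w=0\quad\text{for every }x .
\end{equation}
Put $\beta_x=\alpha_x$ for $0<x\le W$, and $\beta_0=-\alpha_{-W}$. If all
$\beta_x$ vanish, then so do all $\alpha_w$. If $\sum_w\alpha_ww^r=0$ for
$0\le r\le k$, then $\sum_{x=0}^W\beta_xx^r=0$ for $0\le r<k$.
\end{lemm}

\begin{proof}
Condition \eqref{eq:residue} says that $\alpha_{x-W}=-\alpha_x$ for $0<x<W$, and
$\alpha_0=-\alpha_W-\alpha_{-W}$. This gives the first assertion. It also gives
\[
 \sum_w\alpha_w\,g(w)=\sum_{x=0}^W\beta_x\bigl(g(x)-g(x-W)\bigr)
\]
for every polynomial $g$. Every polynomial of degree less than $k$ has the form
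$g(x)-g(x-W)$ with $\deg g\le k$.
\end{proof}

For $x\in\Z/W$ and $j\ge0$ we put
\[
 \theta_{x,j}=\sum_{w\equiv x\bmod W}\ \sum_{y\in V_w}(wu+y)^j .
\]
For each essential type $\tau$ this is a homogeneous element of degree $j$ of
$H^{ev}(F_\tau;\C)[u]$. Here $u$ has degree $1$ and $H^{2i}$ has degree $i$.

\begin{lemm}\label{lemm:separate}
Assume \eqref{eq:small}. Then an essential type is determined by the numbers
$\theta_{x,0}$, $x\in\Z/W$.
\end{lemm}

\begin{proof}
Let $(n_w)$ and $(n'_w)$ be distinct essential types with the same numbers
$\theta_{x,0}$. By \eqref{eq:mom0}, Lemma \ref{lemm:difference} applies to
$\alpha_w=n_w-n'_w$ with $k=h$. So the integers $\beta_x$ are not all zero, and
$\sum\beta_xx^r=0$ for $0\le r<h$.

The positive and negative parts of $\beta$ are therefore distinct multisets of
the same size, with the same power sums up to degree $h-1$. By Newton's
identities this size is at least $h$; this is the classical lower bound in the
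Prouhet--Tarry--Escott problem. Thus $\sum|\beta_x|\ge2h$. Since $\Pi$ is even
and $\Pi(0)=0$, we get
\[
 2S\ge\sum_w|\alpha_w|\,\Pi\Bigl(\frac wW\Bigr)
 =\sum_{x=0}^W|\beta_x|\Bigl(\Pi\Bigl(\frac xW\Bigr)+\Pi\Bigl(1-\frac xW\Bigr)\Bigr)
 \ge2h\mu .
\]
This contradicts \eqref{eq:small}.
\end{proof}

\begin{lemm}\label{lemm:generate}
Assume \eqref{eq:small}, and let $\tau$ be essential. Then all the classes
$\pi_j(w)$ belong to the subalgebra $\mathcal A$ of $H^{ev}(F_\tau;\C)[u]$
generated by $u$ and the $\theta_{x,j}$.
\end{lemm}

\begin{proof}
We use induction on $j$. Let $\alpha_w$ be the image of $\pi_j(w)$ in the vector
space $H^{ev}(F_\tau;\C)[u]/\mathcal A$. The difference between $\theta_{x,j}$
and $\sum_{w\equiv x}\pi_j(w)$ is a polynomial in $u$ and the $\pi_i(w)$ with
$i<j$. Hence \eqref{eq:residue} holds. Define $\beta_x$ as in
Lemma \ref{lemm:difference}, and let $p$ be the number of $x$ with
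$\beta_x\ne0$. We have to show that $p=0$.

If $n_w<j$, then $\pi_j(w)$ is a polynomial in the $\pi_i(w)$ with $i<j$, by
Newton's identities. So $\alpha_w=0$ in this case. Consequently $\beta_x\ne0$
implies
\[
 \begin{cases}
 n_x\ge j\ \text{and}\ n_{x-W}\ge j&\text{if }0<x<W,\\
 n_W\ge j&\text{if }x=W,\\
 n_{-W}\ge j&\text{if }x=0.
 \end{cases}
\]
Different values of $x$ involve different weights, and each contributes at least
$j\mu$ to $S$. Hence $S\ge pj\mu$, and \eqref{eq:small} gives $pj<h$.

If $j\ge h$, it follows that $p=0$. Suppose that $j<h$. By \eqref{eq:momj} and
Lemma \ref{lemm:difference} we have $\sum\beta_xx^r=0$ for $0\le r<h-j$. If
$p\ne0$, the Vandermonde determinant shows that $p\ge h-j+1$. But then
$pj\ge j(h-j+1)\ge h$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weights}]
Assume \eqref{eq:small}. Put $z=2\pi\img/W+u$, and regard $u$ as a formal
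variable. Let
\[
 \mathcal H=\prod_{\tau\ \text{essential}}H^{ev}(F_\tau;\C)[[u]] .
\]
For $0<w<W$ the series $2\sinh((wz+y)/2)$ is invertible. For $w=W$ it is $Wu+y$
times an invertible series. So the Laurent expansion of $I_E$ at $u=0$ is
$J(\ch_zE)$, where
\[
 J(G)=\sum_{\tau\ \text{essential}}\int_{F_\tau}\frac{G\,U_\tau}{\Delta_\tau},
 \qquad \Delta_\tau=\prod_{y\in N_W}(Wu+y),
\]
and $U_\tau\in H^{ev}(F_\tau;\C)[[u]]$ has a non-zero complex number as its
constant term.

Let $\mathcal L$ be the $\C[[u]]$-module of those $G\in\mathcal H$ for which
$J(G)$ has no pole. Since no $I_E$ has a pole, $\mathcal L$ contains the
$\C[[u]]$-algebra $\mathcal B$ generated by the classes $\ch_z(\psi^kV)$. It also
contains the ideal $\mathcal I$ of series having only terms of degree at least
$n$, because $f_\tau+\rank N_W\le n$.

With $\zeta=e^{2\pi\img/W}$ we have
\[
 \ch_z(\psi^kV)=\sum_{x\in\Z/W}\ \sum_{j\ge0}\zeta^{kx}k^j\,\frac{\theta_{x,j}}{j!}.
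\]
The functions $k\mapsto\zeta^{kx}k^j$ on $\Z$ are linearly independent. So
modulo $\mathcal I$ each $\theta_{x,j}$ is a linear combination of the
$\ch_z(\psi^kV)$. Since $\mathcal B+\mathcal I$ is an algebra, $\mathcal L$
contains every polynomial in $u$ and the $\theta_{x,j}$.

Choose an essential type $\tau$ for which $\rho=\rank N_W$ is positive. Choose a
monomial $G$ in the $\pi_j(w)$, of degree $f_\tau$, with $\int_{F_\tau}G\ne0$. By
Lemma \ref{lemm:separate}, some polynomial in the $\theta_{x,0}$ equals $1$ on
$F_\tau$ and $0$ for the other essential types. By Lemma \ref{lemm:generate}, it
follows that the element $G'\in\mathcal H$ which equals $G$ on $F_\tau$ and $0$
elsewhere lies in $\mathcal L$. But $G$ has top degree, so
\[
 J(G')=\frac{c+O(u)}{(Wu)^{\rho}}\int_{F_\tau}G,
\]
where $c\neq0$ is the constant term of $U_\tau$. This has a pole, a
contradiction.
\end{proof}

Take $\Pi(x)=x^2$, for which $\mu=1/2$. Since $|w|/W\ge(w/W)^2$ for $|w|\le W$,
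we obtain from \eqref{eq:s} the following.

\begin{coro}\label{coro:s}
If $h\ge2$, then $s_\tau\ge hW/(2\kappa)$ for every essential type $\tau$.
\end{coro}

\section{Proof of main theorems; II vanishing}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
We may assume that there is an essential type. Let $E$ be a tensor bundle of
degree at most $b$. For an essential type $\tau$, the weights of $E$ on $F_\tau$
have absolute value at most $bW$. As $z\to\pm\infty$ along the real axis, the
contribution of $\tau$ to \eqref{eq:fix} is therefore
\[
 O\bigl(e^{(bW-s_\tau/2)|z|}\bigr).
\]
We have $bW<s_\tau/2$. For $b=0$ this holds because $s_\tau>0$. For $b\ge1$ we
have $h\ge2$, and it follows from Corollary \ref{coro:s}. So the Laurent
polynomial $I_E$ tends to $0$ at both ends, and it is zero.

For the last assertion, note that $(A_{8b+1})$ holds in case (R) and
$(A_{4b+1})$ holds in case (C).
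\end{proof}

\begin{rem}\label{rem:constant}
The polynomials
\[
 \Pi_K(x)=x^2\sum_{k=0}^K\binom{2k}{k}\Bigl(\frac{1-x^2}{4}\Bigr)^k
\]
increase to $|x|$ on $[-1,1]$, and the convergence is uniform by Dini's theorem.
Given $\varepsilon>0$, choose $K$ such that $\mu\ge1-\varepsilon$ for $\Pi_K$.
If $h\ge2K+2$, Proposition \ref{prop:weights} gives
$\kappa s_\tau\ge(1-\varepsilon)hW$. The conclusion of
Theorem \ref{thm:vanishing} then holds for all $b<(1-\varepsilon)h/(2\kappa)$.
\end{rem}

To pass from indices to characteristic numbers we need a lemma on lattice
points. Its proof follows the argument used for hyperplanes in \cite{BHPT}. We
write $\|k\|=\sum|k_i|$.

\begin{lemm}\label{lemm:lattice}
Let $H$ be a non-zero homogeneous polynomial of degree $n\ge1$ in $\ell$
variables with rational coefficients, and let $b\ge1$ be an integer. If $H(k)=0$
for all $k\in\Z^\ell$ with $\|k\|\le b$, then $b<n$ and
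\[
 b^\ell<\ell!\,(2n)^{\ell-1}.
\]
\end{lemm}

\begin{proof}
A polynomial of degree at most $n$ is determined by its values at the points
$k\in\Z_{\ge0}^\ell$ with $\|k\|\le n$, by Newton's interpolation formula. Hence
$b<n$.

We may assume that the coefficients of $H$ are coprime integers. Choose a prime
$p$ with $n<p\le2n$. As $n<p$, there is an $a\in\Z^\ell$ with
$H(a)\not\equiv0\bmod p$. In particular $a\not\equiv0\bmod p$, and the lattice
$\Z a+p\Z^\ell$ has index $p^{\ell-1}$ in $\Z^\ell$.

The convex body $\|k\|\le b$ has volume $(2b)^\ell/\ell!$. If
$b^\ell\ge\ell!\,p^{\ell-1}$, it contains a non-zero point $k$ of this lattice,
by Minkowski's theorem. Since $b<p$, we have $k\equiv ca\bmod p$ with
$c\not\equiv0$. Then $H(k)\equiv c^nH(a)\not\equiv0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Write $d=16b$. In both cases Theorem \ref{thm:vanishing} shows that
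$\Ahat(M,E)=0$ for all tensor bundles $E$ of degree at most $b$.

The characteristic numbers are linear combinations of the numbers
\[
 \int_M\ch_{r_1}(V)\cdots\ch_{r_\ell}(V),\qquad r_i\ge1,\quad \sum r_i=n .
\]
Suppose that one of these is non-zero, and choose it with $\ell$ as large as
possible. Since $\ch_r(V)=0$ for $0<2r\le d$, we have $1\le\ell<\lambda$, where
$\lambda=m/d$.

For $k\in\Z^\ell$ put
\[
 E_k=\bigotimes_{i=1}^\ell\bigl(\psi^{k_i}V-\rank V\bigr).
\]
This is a tensor bundle of degree at most $\|k\|$, and
$\ch(E_k)=\prod_i\sum_{r\ge1}k_i^r\ch_r(V)$. The class $\Ahat(M)-1$ is a
polynomial in the $\ch_r(V)$, $r\ge1$, without constant term. By the maximality
of $\ell$ it does not contribute to $\Ahat(M,E_k)$. Hence
\begin{equation}\label{eq:H}
 \Ahat(M,E_k)=\sum_{r_1+\dots+r_\ell=n}k_1^{r_1}\cdots k_\ell^{r_\ell}
 \int_M\ch_{r_1}(V)\cdots\ch_{r_\ell}(V),
\end{equation}
where all $r_i\ge1$. This is a non-zero homogeneous polynomial in $k$ of degree
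$n$, and it vanishes for $\|k\|\le b$. By Lemma \ref{lemm:lattice},
\[
 m>\frac{b^\ell}{\ell!\,m^{\ell-2}},\qquad\text{that is,}\qquad
 \ell!\Bigl(\frac mb\Bigr)^{\ell}>m .
\]
Since $m/b=16\lambda$ and $\ell!\le\lambda^\ell$, we conclude that
\[
 m<(16\lambda^2)^\ell\le(4\lambda)^{2\lambda}.
\]
This contradicts the hypothesis.
\end{proof}

We can now prove the first inequality of Theorem \ref{thm:threshold}. Since
$m(d)$ is monotone, we may assume that $d$ is a multiple of $16$. A
$d$-connected manifold is then spin. If it has dimension $m$, a non-trivial
circle action and a non-zero Pontrjagin number, then
$d<m<(4\lambda)^{2\lambda}$ with $\lambda=m/d$. Thus
$2\lambda\log(4\lambda)>\log d$, which gives
$\lambda\ge(\frac12-o(1))\log d/\log\log d$.

\begin{note}
Formula \eqref{eq:H} does not involve the connectivity. By
Lemma \ref{lemm:lattice}, whenever some characteristic number is non-zero we have
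$\Ahat(M,E)\ne0$ for some tensor bundle of degree at most $n$. So the examples of
the next section show that, for $d$-connected manifolds,
Theorem \ref{thm:vanishing} cannot be extended beyond degree $O(d\log d)$.
\end{note}

\section{Semi-free actions}

The two propositions of this section complete the proof of
Theorem \ref{thm:threshold}. The first one is applied with
$h=\lfloor d/2\rfloor$.

\begin{prop}
Assume $(A_h)$ with $h\ge2$. If the action is semi-free and some characteristic
number of $M$ is non-zero, then $n>(h-1)\log_3(h/4)$.
\end{prop}

\begin{proof}
The only weights are $0$ and $\pm1$. Using $r=0,1,2$ in \eqref{eq:mom0} and
\eqref{eq:momj}, we see that there is only one type $\tau$, and that
$\pi_j(w)=0$ for $1\le j\le h-2$. The type is essential, since some
$\Ahat(M,E)$ is non-zero. Let $\ell$ be the largest number of factors in a
monomial in the $\pi_j(w)$ with non-zero integral over $F_\tau$. Then
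$n\ge\ell(h-1)$. By Corollary \ref{coro:s}, the rank $\rho=s_\tau$ of the normal
bundle is at least $h/4$.

Let $t$ denote the standard representation of $S^1$. For $k\in\Z^\ell$ put
\[
 E=\bigotimes_{i=1}^\ell\Bigl(\psi^{k_i}V-\sum_wn_wt^{k_iw}\Bigr).
\]
By the maximality of $\ell$, formula \eqref{eq:fix} reduces to
\[
 I_E(z)=\bigl(2\sinh(z/2)\bigr)^{-\rho}
 \sum_{v\in\{0,\pm1\}^\ell}H_v(k)\,e^{(k\cdot v)z},
\]
where
\[
 H_v(k)=\int_{F_\tau}\prod_{i=1}^\ell\sum_{j\ge1}\frac{k_i^j\,\pi_j(v_i)}{j!}.
\]
One of the polynomials $H_v$ is non-zero. Choose $k$ such that this polynomial
does not vanish at $k$ and the $3^\ell$ numbers $k\cdot v$ are distinct. By the
Vandermonde determinant, the exponential sum vanishes at $z=0$ to order less than
$3^\ell$. Since $I_E$ has no pole, $3^\ell>\rho\ge h/4$.
\end{proof}

\begin{prop}\label{prop:example}
For every sufficiently large $d$ there is a closed $d$-connected manifold of
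dimension at most $108\,d\lceil10\log d\rceil$ which has a semi-free circle
action and a non-zero Pontrjagin number.
\end{prop}

We follow the method of Conner and Floyd \cite{CF}: we prescribe the fixed point
set and then fill in the free part. Two standard facts will be used. Let
$Y\to BO$ be a fibration, with $Y$ simply connected and of finite type. First,
the bordism groups of manifolds whose stable tangent bundle is lifted to $Y$ are
rationally isomorphic to $H_*(Y;\Q)$, by the Pontrjagin--Thom construction.
Second, if such a manifold has dimension at least $2d+2$, its map to $Y$ can be
made $(d+1)$-connected by surgeries in the interior \cite[Section 3]{K}.

Put $\ell=\lceil10\log d\rceil$ and $\rho=18d$. Let
\[
 X=BO\langle d+1\rangle\times BU(\rho)\langle d+1\rangle
\]
be the product of the $d$-connected covers. Let $T$ and $N$ be the universal
bundles on the two factors. Let $\xi_j=j!\ch_j(N)$ and
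$\eta_j=j!\ch_j(T\otimes\C)$. The ring $H^*(X;\Q)$ is the polynomial ring on the
$\xi_j$ with $d<2j\le2\rho$ and the $\eta_j$ with $j$ even and $2j>d$. Let $\fm$
be its augmentation ideal. The classes $\xi_j$ and $\eta_j$ vanish for
$0<2j\le d$, and $\xi_j\in\fm^2$ for $j>\rho$. For even $r>0$ we put
\begin{equation}\label{eq:Q}
 Q_r=\eta_r+2\sum_{y\in N}\bigl((1+y)^r-1\bigr)
 =\eta_r+2\sum_{j=1}^r\binom rj\xi_j\in\fm .
\end{equation}
By a \emph{word} of weight $\sum r_i$ we mean a product $G=\prod Q_{r_i}$. The
empty product is allowed. Let $c(N)$ be the total Chern class.

\begin{lemm}\label{lemm:functional}
For large $d$ there are an integer $f\ge2\ell d$, a class
$\varphi\in H_{2f}(X;\Q)$, and an integer $n$ with $f+\rho\le n\le54\ell d$, such
that $\varphi(G/c(N))$ is zero for all words $G$ of weight less than $n$ and is
non-zero for some word of weight $n$.
\end{lemm}

\begin{proof}
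Call the $16d$ generators $\xi_{2i},\eta_{2i}$ with $d\le i<9d$ \emph{active}.
Let $\fa$ be the ideal generated by the other generators. There are at least
$(16d)^\ell/\ell!$ monomials with $\ell$ factors in the active generators. For
such a monomial, let $\nu$ be the sum of the indices $i$. By the symmetry
$i\mapsto10d-1-i$, at least half of the monomials have $\nu\le5\ell d$. Hence
some value $\nu$, with $\ell d\le\nu\le5\ell d$, is taken by at least
\begin{equation}\label{eq:unknown}
 \frac{(16d)^\ell}{10\ell d\cdot\ell!}
\end{equation}
monomials. Put $f=2\nu$. We look for a functional $\varphi$ on $H^*(X;\Q)$ which
vanishes on all other monomials in the generators. Such a functional annihilates
$\fa+\fm^{\ell+1}$.

We impose the condition $\varphi(G/c(N))=0$ for all words of weight less than
$f+\rho$. It holds automatically for words with more than $\ell$ factors. For the
remaining words, the numbers $r_i/2$ form a partition with at most $\ell$ parts
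and with sum at most $(5\ell+9)d$. Adding $(\ell,\ell-1,\dots,1)$, we get a set
of $\ell$ distinct positive integers with sum at most $R=(5\ell+9)d+\ell^2$. The
number of conditions is therefore at most
\[
 \frac1{\ell!}\binom R\ell\le\frac1{\ell!}\Bigl(\frac{2.72\,R}{\ell}\Bigr)^\ell
 \le\frac{(14d)^\ell}{\ell!}
\]
for large $d$. This is less than \eqref{eq:unknown}, because
$(8/7)^\ell\ge d^{1.3}>10\ell d$. So there is a solution $\varphi\ne0$.

It remains to find a word of weight at most $54\ell d$ with
$\varphi(G/c(N))\ne0$. Modulo $\fa+\fm^2$, for even $r\ge18d$ we have
\[
 Q_r\equiv2\sum_{d\le i<9d}\binom r{2i}\xi_{2i}.
\]
The polynomials $\binom r{2i}$ in $r$ have distinct degrees less than $18d$. So
they are linearly independent on the $18d$ even integers in $[18d,54d)$. Hence
each active $\xi_{2i}$ is congruent modulo $\fa+\fm^2$ to a linear combination of
the $Q_r$ with $r<54d$. By \eqref{eq:Q} with $r=2i$, the same is true of each
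active $\eta_{2i}$.

It follows that, modulo $\fa+\fm^{\ell+1}$, each monomial with $\ell$ active
factors is a linear combination of words with $\ell$ factors and of weight at
most $54\ell d$. For one of these words $\varphi(G)\neq0$, and
$\varphi(G/c(N))=\varphi(G)$. We let $n$ be the least weight of a word with
$\varphi(G/c(N))\ne0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:example}]
Replace $\varphi$ by a non-zero multiple. Then it is represented by a closed
manifold $F$ of dimension $2f$, with a map to $X$ under which $T$ pulls back to
the stable tangent bundle. By surgery we may assume that $F$ is $d$-connected.
Let $N'$ be the sum of the pull-back of $N$ and a trivial bundle, of total rank
$\rho'=n-f\ge\rho$. Adding a trivial bundle changes neither the total Chern class
nor the classes $Q_r$. Let $S^1$ act on $N'$ by scalar multiplication. The
quotient of the sphere bundle $S(N')$ is the projective bundle $\PP(N')$, of
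dimension $2n-2$.

Let $L$ be the dual of the tautological line bundle on $\PP(N')$, and let
$x=c_1(L)$. Stably we have
\[
 T\PP(N')=\gamma+\rho'L,\qquad\text{where}\quad\gamma=TF+(N'-\rho')\otimes L .
\]
The stable real bundle $\gamma$ is trivial on a fiber of $\PP(N')\to F$. The
inclusion of the fiber is $d$-connected, since $F$ is. So $\gamma$ is trivial on
the $d$-skeleton, and it lifts to $BO\langle d+1\rangle$. Thus the stable tangent
bundle of $\PP(N')$ lifts to
\[
 Y=BO\langle d+1\rangle\times\C P^\infty,
\]
where $Y\to BO$ classifies the sum of the universal bundle and $\rho'$ copies of
the hyperplane bundle.

The rational bordism class of this lift is determined by the integrals of
monomials in $x$ and the classes
\[
 r!\ch_r(\gamma\otimes\C)=\eta_r+2\sum_{y\in N'}\bigl((x+y)^r-x^r\bigr)
 \qquad(r\ \text{even}).
\]
For a polynomial $g(x)$ over $H^*(F;\Q)$, the integral over $\PP(N')$ is the
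coefficient of $x^{-1}$ in $\int_Fg(x)/\prod_{y\in N'}(x+y)$. By homogeneity, the
integrals in question are therefore the numbers $\varphi(G/c(N))$ for words $G$
of weight at most $n-1$. They all vanish. Hence, for some $a\ge1$, the union of
$a$ copies of $\PP(N')$ bounds a compact manifold $Z$ over $Y$. By surgery we may
assume that $Z\to Y$ is $(d+1)$-connected.

Let $\tilde Z\to Z$ be the circle bundle induced by $S^\infty\to\C P^\infty$. Its
boundary consists of $a$ copies of $S(N')$. The map
$\tilde Z\to BO\langle d+1\rangle\times S^\infty$ is $(d+1)$-connected, so
$\tilde Z$ is $d$-connected. Glue a copy of the disc bundle $D(N')$ to each
boundary component. We obtain a closed manifold $M$ of dimension $2n$ with a
semi-free circle action. Its fixed point set consists of $a$ equally oriented
copies of $F$.

Both $D(N')$ and $S(N')$ are $d$-connected, because $F$ is and $2\rho'-1>d$. By
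the van Kampen theorem and the Mayer--Vietoris sequence, $M$ is $d$-connected.

Finally let $G=\prod Q_{r_i}$ be a word of weight $n$ with
$\varphi(G/c(N))\ne0$. The class $P_r-2\rho'u^r$ is an equivariant lift of
$r!\ch_r(TM\otimes\C)$. Its restriction to $F$ becomes $Q_r$ for $u=1$, and the
equivariant Euler class of $N'$ becomes $c(N)$. The localization formula in
equivariant cohomology \cite{AB} gives
\[
 \int_M\prod_ir_i!\ch_{r_i}(TM\otimes\C)=\pm a\,\varphi\bigl(G/c(N)\bigr)\ne0 .
\]
So $M$ has a non-zero Pontrjagin number, and $\dim M=2n\le108\ell d$.
\end{proof}

\begin{thebibliography}{BHPT}

\bibitem[AB]{AB} M. F. Atiyah and R. Bott, \emph{The moment map and equivariant
cohomology}, Topology \textbf{23} (1984), 1--28.

\bibitem[AH]{AH} M. F. Atiyah and F. Hirzebruch, \emph{Spin-manifolds and group
actions}, Essays on Topology and Related Topics, Springer, 1970, 18--28.

\bibitem[AS]{AS} M. F. Atiyah and I. M. Singer, \emph{The index of elliptic
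operators: III}, Ann. of Math. \textbf{87} (1968), 546--604.

\bibitem[BHPT]{BHPT} I. B\'ar\'any, G. Harcos, J. Pach and G. Tardos,
\emph{Covering lattice points by subspaces}, Period. Math. Hungar. \textbf{43}
(2001), 93--103.

\bibitem[BT]{BT} R. Bott and C. Taubes, \emph{On the rigidity theorems of
Witten}, J. Amer. Math. Soc. \textbf{2} (1989), 137--186.

\bibitem[CF]{CF} P. E. Conner and E. E. Floyd, \emph{Differentiable Periodic
Maps}, Springer, 1964.

\bibitem[D]{D} A. Dessai, \emph{Cyclic actions and elliptic genera},
arXiv:math/0104255.

\bibitem[Ha1]{Ha1} A. Hattori, \emph{Spin$^c$-structures and $S^1$-actions},
Invent. Math. \textbf{48} (1978), 7--31.

\bibitem[Ha2]{Ha2} A. Hattori, \emph{Orbifold elliptic genera and rigidity},
arXiv:math/0501391.

\bibitem[Hi]{Hi} F. Hirzebruch, \emph{Elliptic genera of level $N$ for complex
manifolds}, Differential Geometrical Methods in Theoretical Physics, Kluwer,
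1988, 37--63.

\bibitem[HS]{HS} F. Hirzebruch and P. Slodowy, \emph{Elliptic genera,
involutions, and homogeneous spin manifolds}, Geom. Dedicata \textbf{35} (1990),
309--343.

\bibitem[K]{K} M. Kreck, \emph{Surgery and duality}, Ann. of Math. \textbf{149}
(1999), 707--754.

\bibitem[L]{L} K. Liu, \emph{On modular invariance and rigidity theorems},
J. Differential Geom. \textbf{41} (1995), 343--396.

\bibitem[T]{T} C. Taubes, \emph{$S^1$ actions and elliptic genera}, Comm. Math.
Phys. \textbf{122} (1989), 455--526.

\bibitem[W]{W} E. Witten, \emph{The index of the Dirac operator in loop space},
Lecture Notes in Math. \textbf{1326}, Springer, 1988, 161--181.

\end{thebibliography}

\end{document}
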